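\documentclass[11pt]{article}
\usepackage{latexsym,amsmath,amssymb}
\usepackage[margin=1in]{geometry}

\newcommand{\qed}{\mbox{$\Box$}\vspace{\baselineskip}}
\newenvironment{proof}{\noindent {\bf Proof:}}{{\qed}}
\newenvironment{proof_}[1]{\noindent {\bf #1:}}{{\qed}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}

\DeclareMathOperator{\per}{per}
\DeclareMathOperator{\ham}{ham}
\DeclareMathOperator{\hp}{path}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\sgn}{sgn}
\newcommand{\Prob}{\mathbb{P}}
\newcommand{\Ex}{\mathbb{E}}

\begin{document}

\title{Hamiltonian cycles, rook placements\\ and spanning trees in expanders}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
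We give determinant formulas for the numbers of Hamiltonian cycles and
Hamiltonian paths in every $d$-regular graph, digraph or bipartite graph
with a spectral gap and at least polylogarithmic degree. The formulas are
correct up to a factor $\exp(n\,(\log n)^{O(1)}/d^{2})$, so they are
asymptotically exact when $d \geq n^{1/2+\varepsilon}$. In particular, all
these digraphs are Hamiltonian. In the bipartite case the formulas do not
depend on the graph, and the relation between Hamiltonian paths, rook
placements and spanning trees known for Ferrers graphs holds to the same
accuracy.
\end{abstract}

\section{Introduction and preliminaries}

The spanning trees of a graph are counted by a determinant. The perfect
matchings of a bipartite graph, or rook placements on its board, are counted
by a permanent. For Hamiltonian paths and cycles even existence is hard to
decide, and there are few graphs in which their number is known with any
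precision. Ferrers graphs are an exception. Let $G$ be a bipartite graph with
$n$ vertices in each part, $h(G)$ Hamiltonian paths, $r(G)$ perfect matchings
and $\tau(G)$ spanning trees. Ehrenborg and van Willigenburg~\cite{EvW}
showed that a Ferrers graph satisfies $n^{2}\tau(G) = \prod_{v} \deg(v)$. By
adapting Joyal's proof of Cayley's formula~\cite{Joyal} they deduced that
$h(G) = r(G)^{2}$. Hence
\begin{equation}
  h(G) = r(G)^{2} \cdot \frac{n^{2} \cdot \tau(G)}{\prod_{v} \deg(v)} .
\label{eq_Joyal}
\end{equation}
Ho~\cite{Ho} recently proved Ehrenborg's conjecture that the fraction
in~(\ref{eq_Joyal}) is at most $1$ for every connected bipartite graph, and
showed that it equals $1$ only for Ferrers graphs. Thus the first of the two
equalities extends to no other graph.

In this paper we show that~(\ref{eq_Joyal}) does extend, in asymptotic form,
to regular expanders, and we count their Hamiltonian paths and cycles. Let
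$A$ be the adjacency matrix of a $d$-regular digraph on $n$ vertices, and
obtain $E$ from $A/d$ by subtracting $1/n$ from each entry. Suppose that
$\|E\|$ is bounded away from $1$ and that $d$ exceeds a fixed power of
$\log n$. First, we evaluate the permanent of $A$. Second, and this is our
main result, we prove that the number of Hamiltonian cycles is
\begin{equation}
  (n-1)! \cdot \left(\frac{d}{n}\right)^{n} \cdot
  \frac{\det(I-E)}{\sqrt{\det(I-EE^{T})}} \cdot
  \exp\left(\pm \frac{n\,(\log n)^{O(1)}}{d^{2}}\right) .
\label{eq_main}
\end{equation}
Lastly, we treat paths and bipartite graphs. There the determinants cancel,
and every $d$-regular bipartite expander has $n!^{2} \cdot (d/n)^{2n-1}$
Hamiltonian paths, up to the same error.

The number of Hamiltonian cycles was determined up to a factor $e^{o(n)}$ by
Cuckler and Kahn~\cite{CK} for Dirac graphs, by Ferber, Krivelevich and
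Sudakov~\cite{FKS} for dense, nearly regular oriented graphs, and by
Krivelevich~\cite{Kr} for strong spectral expanders. The existence of a
Hamiltonian cycle in undirected expanders was studied by Krivelevich and
Sudakov~\cite{KS}. It was proved for small constant $\|E\|$ by Dragani\'c,
Montgomery, Munh\'a Correia, Pokrovskiy and Sudakov~\cite{DMMPS}, and for weak
expanders of polylogarithmic degree by Brada\v{c} and Janzer~\cite{BJ}. We use
none of these results. For digraphs in our range we know of no earlier proof
even of existence. When $d$ is linear in $n$, our formula for the permanent is
due to McCullagh~\cite{Mc}. In that range one can also approach~(\ref{eq_main})
by combining his formula with an identity of Goulden and Jackson~\cite{GJ},
and to our recollection this has recently been done for tournaments. For
sparse graphs the identity involves exponentially large cancellation, and we
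take a different route.

We work with matrices. Let $J$ denote the square matrix whose entries all
equal the reciprocal of its order, and let $\|\cdot\|$ be the operator norm.
For a square matrix $A$ and a permutation $\sigma$ put
$A(\sigma) = \prod_{i} A_{i,\sigma(i)}$. Then $\per(A)$ is the sum of
$A(\sigma)$ over all permutations, and $\ham(A)$ is the sum over those with
exactly one cycle. We write $\Sigma$ for the permutation matrix with
$\Sigma_{i,\sigma(i)} = 1$, and $A_{\sigma} = A\Sigma^{T}$ for the matrix with
entries $A_{a,\sigma(b)}$. A \emph{line} is a row or a column.

\begin{definition}
Let $0 < \delta \leq 1$, let $t = \lceil 20\,\delta^{-1} \log n \rceil$, and
let $d \geq t^{500}$ be real. A doubly stochastic $n \times n$ matrix $B$ is a
\emph{$(d,\delta)$-expander} if
\begin{itemize}
\item every entry of $B$ is at most $1/d$, and
\item the matrix $E = B - J$ satisfies $\|E\| \leq 1-\delta$.
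\end{itemize}
We write $X \approx Y$ to mean that $X = Y \cdot \exp(O(t^{50} n/d^{2}))$.
\end{definition}

Throughout, $B$ is a $(d,\delta)$-expander, $n$ exceeds an absolute constant,
and implied constants are absolute. The gap $\delta$ may depend on $n$. Since
$d \leq n$, the relation $\approx$ absorbs factors $1+O(1/n)$. We fix the
parameters
$$ s = t^{10}, \qquad L = 2t^{4}, \qquad \xi = t^{-30}, \qquad
   \zeta = s^{4}/d , $$
and note that $\delta \geq 1/t$ and $(1-\delta/2)^{t} \leq n^{-10}$. We have
not optimized the exponents. Sections~\ref{sec_local} to~\ref{sec_ham} use
only $d \geq t^{400}$.

\section{Placements containing given rooks}
\label{sec_local}

We begin by showing that a few rooks of a random placement behave almost
independently. We will need this for matrices that are only nearly doubly
stochastic.

\begin{definition}
Let $D \geq \sqrt{d}$ and $0 \leq \varepsilon \leq 2\xi$. A nonnegative matrix
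$A$ of order $m \leq n$ is \emph{$(D,\varepsilon)$-balanced} if its entries are
at most $1/D$, its line sums are within $\varepsilon$ of $1$, and
$\|A - J\| \leq 1 - \delta + 2\varepsilon$.
\end{definition}

This property is preserved by permuting the columns, and it implies
$m \geq D/2$. The matrix $B$ is $(d,0)$-balanced.

A \emph{cycle weight} is a function $w$ from the positive integers to $[0,1]$
with $w(\ell) = 1$ for $\ell \geq s$. A positive function $f$ on permutations
is \emph{smooth} if composing with a transposition changes it by a factor of
at most $e^{s/D}$. Given $w$, $f$ and a set $U$ of indices, let
$$ W(\sigma) = f(\sigma) \cdot \prod_{\gamma} w(|\gamma|) , $$
where $\gamma$ ranges over the cycles of $\sigma$ that are disjoint from $U$.
A \emph{partial placement} $\alpha$ is a set of cells, no two on a line. We
view $\sigma$ as the placement $\{(i,\sigma(i))\}$ and define
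$$ Z(\alpha) = \sum_{\sigma \supseteq \alpha} W(\sigma) \cdot
   \prod_{(i,j) \in \sigma - \alpha} A_{ij} . $$

\begin{theorem}
Let $A$ be $(D,\varepsilon)$-balanced, and let $\alpha$ be a partial placement
of at most $s$ cells whose columns belong to $U$. Then
$$ Z(\alpha) = \left(1 + O(s^{2}\varepsilon + s^{4}/D)\right) \cdot
   Z(\emptyset) . $$
\label{thm_local}
\end{theorem}

The proof moves a rook along a random alternating path. Such paths have been
used to compare numbers of perfect and nearly perfect matchings
in~\cite{JS,ENO}.

\begin{lemma}
Let $P$ be $(D,\varepsilon)$-balanced of order $m$, and let $1 \leq k \leq s$.
The line sums of $P^{k}$ are at most $2$. Its entries are at most $2/D$, and at
most $2/m$ if $k \geq t$. The entries of $P^{s}$ equal
$(1+O(s\varepsilon + 1/n))/m$.
\label{lem_mix}
\end{lemma}
\begin{proof}
The first two bounds follow from $(1+\varepsilon)^{s} \leq 3/2$. There is a
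nonnegative matrix $N$, with line sums at most $2\varepsilon$, such that
$\hat{P} = P/(1+\varepsilon) + N$ is doubly stochastic. Then
$\|\hat{P} - J\| \leq 1-\delta+5\varepsilon \leq 1-\delta/2$. Hence for
$k \geq t$ the entries of $\hat{P}^{k}$ are within $n^{-10}$ of $1/m$, which
gives the third bound. Finally, entrywise we have
$$ 0 \leq \hat{P}^{s} - (1+\varepsilon)^{-s} P^{s} \leq
   \sum_{k=0}^{s-1} \hat{P}^{k} N \hat{P}^{s-1-k} . $$
In each term one exponent is at least $t$, so its entries are at most
$4\varepsilon/m$.
\end{proof}

\begin{proof_}{Proof of Theorem~\ref{thm_local}}
Let $\beta$ be a partial placement with fewer than $s$ cells. Let $j \in U$ be
a column and $i \neq i'$ be rows, all unused by $\beta$. Put
$\eta = s\varepsilon + s^{3}/D$. We claim that
\begin{equation}
  Z(\beta \cup (i,j)) \leq (1+O(\eta)) \cdot Z(\beta \cup (i',j)) .
\label{eq_move}
\end{equation}
This suffices. Indeed, $Z(\beta) = \sum_{i} A_{ij} Z(\beta \cup (i,j))$, where
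the sum is over the unused rows, and these coefficients add up to
$1 + O(\varepsilon + s/D)$. So each $Z(\beta \cup (i,j))$ equals
$(1+O(\eta)) Z(\beta)$, and we may add the cells of $\alpha$ one at a time.

Fix $\sigma \supseteq \beta \cup (i,j)$ and let $P = A_{\sigma}$. Give a walk
$i = i_{0}, i_{1}, \ldots, i_{s} = i'$ the weight
$\prod_{k<s} P_{i_{k},i_{k+1}}$. Say that $a$ and $b$ are \emph{near} if
$b = \sigma^{h}(a)$ for some $h$ with $|h| \leq s$. Call the walk \emph{clean}
if it visits no row of $\beta$, and $i_{k}$ is not near $i_{l}$ whenever
$k<l$ and $(k,l) \neq (0,s)$.

By Lemma~\ref{lem_mix}, the walks through a given row of $\beta$ at a given
time have weight at most $4/(Dm)$. Now consider the walks with $i_{k}$ near
$i_{l}$, for a given pair $(k,l)$ as above. The times $k$ and $l$ cut a walk
into three parts. We can choose one of the two outer parts so that it and the
middle part both have positive length, and one of the two has length at least
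$t$. For given $i_{k}$ and $i_{l}$ these two parts contribute at most $4/(Dm)$.
Summing over the other outer part and over the at most $2s+1$ near points
gives $O(s/(Dm))$. Hence the clean walks have total weight $(1-O(\eta))/m$.

Given a clean walk, define $\sigma'$ by $\sigma'(i_{k}) = \sigma(i_{k+1})$ for
$k<s$, by $\sigma'(i_{s}) = j$, and by $\sigma' = \sigma$ elsewhere. Then
$\sigma' \supseteq \beta \cup (i',j)$. Let us compare $W(\sigma')$ with
$W(\sigma)$. A cycle of $\sigma'$ that avoids the walk is a cycle of $\sigma$.
The cycle through $i_{s}$ meets $U$. Suppose that another cycle contains some
$i_{k}$ and is shorter than $s$. After $i_{k}$ it follows
$\sigma(i_{k+1}), \sigma^{2}(i_{k+1}), \ldots$ until it meets the walk again,
at a point near $i_{k+1}$. This point is $i_{k+1}$ if $k<s-1$, and $i_{0}$ if
$k=s-1$. So the cycle contains all of $i_{0}, \ldots, i_{s-1}$, which is a
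contradiction. As $\sigma'$ differs from $\sigma$ by $s$ transpositions, we
obtain $W(\sigma') \geq e^{-s^{2}/D} \, W(\sigma)$.

The permutation $\sigma'$ and the reversed walk determine $\sigma$ and the
walk, and
$$ \prod_{(a,b) \in \sigma - \beta - (i,j)} A_{ab} \cdot
   \prod_{k<s} A_{i_{k},\sigma(i_{k+1})}
 = \prod_{(a,b) \in \sigma' - \beta - (i',j)} A_{ab} \cdot
   \prod_{k<s} A_{i_{k+1},\sigma'(i_{k})} . $$
The last product is the weight of the reversed walk in $A_{\sigma'}$. For fixed
$\sigma'$ these weights add up to at most $(1+O(\eta))/m$. Multiplying by
$W(\sigma')$ and summing over $\sigma$ and the clean walks
proves~(\ref{eq_move}).
\end{proof_}

Taking $U$ to consist of all indices gives the following.

\begin{corollary}
Let $A$ be $(D,\varepsilon)$-balanced with $\per(A)>0$, let $f$ be smooth, and
choose $\sigma$ with probability proportional to $f(\sigma) A(\sigma)$. Then
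$\sigma$ contains a given partial placement $\alpha$ of at most $s$ cells with
probability
$(1 + O(s^{2}\varepsilon + s^{4}/D)) \prod_{(i,j) \in \alpha} A_{ij}$.
\label{cor_local}
\end{corollary}

For $A = B$ the relative error in both results is $O(\zeta)$.

\section{The number of rook placements}

\begin{theorem}
The permanent of a $(d,\delta)$-expander $B$ satisfies
$$ \per(B) \approx \frac{n!}{n^{n}} \cdot \det(I - EE^{T})^{-1/2} . $$
\label{thm_per}
\end{theorem}

For a permutation $\sigma$ define
$$ K = (I - E\Sigma^{T})^{-1} E = \sum_{k \geq 0} (B_{\sigma}^{k} B - J) . $$
Then $K = E + B_{\sigma} K$, and the rows of $K$ sum to zero. For a matrix
$\Theta$ put $Q(\Theta) = \sum_{k=0}^{t-1} (B\Theta^{T})^{k} B$. The entries
of $Q(\Sigma)$ lie between $0$ and $t/d$, and
$K = Q(\Sigma) - tJ + O(n^{-9})$ entrywise.

Suppose that $\sigma(i) = j$ and $\sigma(a) = c$, and obtain $\sigma'$ by
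exchanging these two values. Then $\Sigma'^{T} = \Sigma^{T} + xy^{T}$, where
$x = e_{c} - e_{j}$ and $y = e_{i} - e_{a}$. The formulas for a rank one update
give
\begin{equation}
  K' = K + \frac{K x y^{T} K}{1 - y^{T} K x} , \qquad
  \frac{\det(I - E\Sigma'^{T})}{\det(I - E\Sigma^{T})}
  = 1 - y^{T} K x = 1 + O(t/d) .
\label{eq_update}
\end{equation}

\begin{lemma}
Let $f$ be smooth, with $D=d$, and choose $\sigma$ with probability
proportional to $f(\sigma) B(\sigma)$. If $X$ is $I$ or $BB^{T}$, and
$1 \leq k \leq t$, then
$\Ex \tr(B_{\sigma}^{k} X) = \tr((BB^{T})^{k} X) + O(\zeta n/d)$.
\label{lem_trace}
\end{lemma}
\begin{proof}
Expand
$$ \tr(B_{\sigma}^{k} X) = \sum B_{a_{0}c_{1}} \Sigma_{a_{1}c_{1}}
   B_{a_{1}c_{2}} \Sigma_{a_{2}c_{2}} \cdots \Sigma_{a_{k}c_{k}}
   X_{a_{k}a_{0}} . $$
The other trace is the same sum with $B$ in place of $\Sigma$, and it is at
most $n/d$. Fix $1 \leq h < l \leq k$. In either sum the terms with
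$a_{h} = a_{l}$ add up to $\sum_{a} M_{aa} M'_{aa}$, where $M$ and $M'$ are
products of doubly stochastic matrices, each with a factor $B$. This is at most
$n/d^{2}$, and the same bound holds for the terms with $c_{h} = c_{l}$. To the
remaining terms apply Corollary~\ref{cor_local}.
\end{proof}

Let $\rho$ be the average of the permanents of the $n^{2}$ submatrices of $B$
of order $n-1$, divided by $\per(B)$. Theorem~\ref{thm_local} gives
$\rho = 1 + O(\zeta)$. We need the next term.

\begin{proposition}
We have
$n \cdot (1-\rho) = \sum_{k \geq 1} \tr((EE^{T})^{k}) + O(t^{2} \zeta n/d)$.
\label{prop_rho}
\end{proposition}
\begin{proof}
For a function $g$ of $(\sigma,i,j)$ define
$$ S_{0}[g] = \sum_{i,j} \sum_{\sigma} \frac{B(\sigma)}{\per(B)} \cdot g ,
   \qquad
   S_{1}[g] = \sum_{i,j} \: \sum_{\sigma : \sigma(i) = j}
   \frac{\prod_{a \neq i} B_{a,\sigma(a)}}{\per(B)} \cdot g . $$
Then $S_{1}[E_{ij}] = n(1-\rho)$. From a triple $(\sigma,i,j)$ with
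$\sigma(i) = j$, choose a column $c$ with probability $B_{ic}$, let
$a = \sigma^{-1}(c)$, and move to $(\sigma',a,j)$ with $\sigma'$ as above. This
Markov chain is reversible for the weights in $S_{1}$. Hence $K'_{aj}$, averaged
over $c$, has the same sum as $K_{ij}$. On the other hand, the average of
$K_{ij} - K_{aj}$ over $c$ is $E_{ij}$. By~(\ref{eq_update}) we obtain
\begin{equation}
  n \cdot (1-\rho) = S_{1}\left[ \sum_{a,c} B_{ic} \Sigma_{ac} \cdot
  \frac{(K_{ac} - K_{aj})(K_{ij} - K_{aj})}{1 + O(t/d)} \right] .
\label{eq_stationary}
\end{equation}

We now replace $S_{1}$ by $S_{0}$. With $Q = Q(\Theta)$, put
$$ \Phi(\Theta) = Q_{ij} + \sum_{a,c} B_{ic} \Theta_{ac} Q_{aj} , \qquad
   \Psi(\Theta) = \sum_{a,c} B_{ic} \Theta_{ac}
   (Q_{ac} - Q_{aj})(Q_{ij} - Q_{aj}) . $$
The bracket in~(\ref{eq_stationary}) is
$\Psi(\Sigma) + O(t^{2}/d^{2}) \Phi(\Sigma) + O(n^{-9})$. From now on let
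$\Theta$ be $\Sigma$ with row $i$ and column $j$ set to zero. We claim that, for
all $\sigma$, $i$ and $j$,
\begin{equation}
  \Phi(\Sigma) - \Phi(\Theta) = O(t/d) \cdot \Phi(\Sigma) , \qquad
  \Psi(\Sigma) - \Psi(\Theta) = O(t^{2}/d^{2}) \cdot \Phi(\Sigma) .
\label{eq_delete}
\end{equation}
Cutting a term of $Q(\Sigma)$ at a deleted entry shows that
$$ 0 \leq Q(\Sigma)_{uv} - Q(\Theta)_{uv} \leq
   Q(\Sigma)_{uj} \, Q(\Sigma)_{\sigma^{-1}(j),v}
   + Q(\Sigma)_{u,\sigma(i)} \, Q(\Sigma)_{iv} . $$
This is at most $2t^{2}/d^{2}$, and for $v=j$ it is at most
$(t/d)(Q(\Sigma)_{uj} + Q(\Sigma)_{ij})$. These bounds handle $Q_{ij}$ and the
pairs $(a,c)$ with $\Theta_{ac} = 1$. The deleted pair with $c=j$ has
coefficient $B_{ij} \leq \Phi(\Sigma)$. The deleted pair with $a=i$ contributes
zero to $\Psi(\Sigma)$ and at most $Q(\Sigma)_{ij}/d$ to $\Phi(\Sigma)$. This
proves~(\ref{eq_delete}).

A monomial in the entries of $\Theta$ is either identically zero or the
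indicator of $\sigma \supseteq \alpha$, where $\alpha$ is a partial placement
avoiding row $i$ and column $j$. If $|\alpha| \leq 2t$ then
$Z(\alpha \cup (i,j)) = (1+O(\zeta)) Z(\alpha)$, by Theorem~\ref{thm_local}
with $W=1$. Hence $S_{1}[g] = (1+O(\zeta)) S_{0}[g]$ whenever $g$ is, for each
$i$ and $j$, a polynomial in $\Theta$ of degree at most $2t$ with nonnegative
coefficients. Now $\Phi(\Theta)$ is such a polynomial, and $\Psi(\Theta)$ is a
signed sum of four of them, each at most $(t/d)\Phi(\Theta)$. Since
$S_{0}[\Phi(\Sigma)] = 2tn$, it follows from~(\ref{eq_delete}) that
$S_{1}[\Phi(\Sigma)] = O(tn)$, and then that
$$ n \cdot (1-\rho) = S_{0}[\Psi(\Sigma)] + O(t^{2} \zeta n/d) . $$

Finally, fix $\sigma$ and replace $Q$ by $K$ in $\Psi(\Sigma)$. The terms
containing $K_{ac}$ vanish when summed over $j$. The others, summed over $i$ and
$j$, give
$$ \tr(K^{T}K) - \tr(K^{T} B_{\sigma} K) = \tr(KE^{T})
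   = \sum_{k \geq 0} \left( \tr(B_{\sigma}^{k} BB^{T}) - 1 \right) . $$
The terms with $k>t$ contribute $O(n^{-8})$, and Lemma~\ref{lem_trace}
completes the proof.
\end{proof}

\begin{proof_}{Proof of Theorem~\ref{thm_per}}
For $0 \leq u \leq 1$ the matrix $J + uE$ is a $(d,\delta)$-expander. Let
$\rho_{u}$ be its value of $\rho$. Differentiating the permanent gives
$$ u \cdot \frac{\partial}{\partial u} \log \per(J+uE) = n \cdot (1-\rho_{u})
   = \sum_{k \geq 1} u^{2k} \tr((EE^{T})^{k}) + O(t^{2} \zeta n/d) . $$
Divide by $u$ and integrate from $n^{-3}$ to $1$. At $u = n^{-3}$ the entries
are $(1+O(n^{-2}))/n$, so the permanent is $(1+O(1/n)) \, n!/n^{n}$.
\end{proof_}

\section{The number of Hamiltonian cycles}
\label{sec_ham}

We come to the main result.

\begin{theorem}
Every $(d,\delta)$-expander $B$ satisfies
$$ \ham(B) \approx \frac{\det(I-E)}{n} \cdot \per(B)
   \approx \frac{(n-1)!}{n^{n}} \cdot
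   \frac{\det(I-E)}{\sqrt{\det(I-EE^{T})}} . $$
In particular, $\ham(B) > 0$.
\label{thm_ham}
\end{theorem}

The determinant $\det(I-E)$ is the cost of avoiding short cycles, and the
factor $1/n$ comes from the long ones. We treat the short cycles by an
induction like the one in the proof of the Lov\'asz local lemma. For a directed
cycle $\gamma$, let $B(\gamma)$ be the product of the entries of $B$ along it.

\begin{proposition}
Let $w$ be a cycle weight, and let $W(\sigma)$ be the product of $w(|\gamma|)$
over all cycles $\gamma$ of $\sigma$. Then
$$ \sum_{\sigma} W(\sigma) B(\sigma) \approx \per(B) \cdot
   \exp\left( - \sum_{\ell < s} (1-w(\ell)) \cdot \frac{\tr(B^{\ell})}{\ell}
   \right) . $$
The permutations having a given cycle $\gamma$ of length less than $s$
contribute a proportion of at most $2B(\gamma)$ to this sum.
\label{prop_short}
\end{proposition}
\begin{proof}
Write $Z_{U}(\alpha)$ for the sum in Theorem~\ref{thm_local} with $A=B$ and
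$f=1$, and put $Z_{U} = Z_{U}(\emptyset)$. This number increases with $U$. It is
the desired sum when $U$ is empty, and it is $\per(B) > 0$ when $U$ consists of
all indices. For $u \notin U$ we have
\begin{equation}
  Z_{U \cup u} - Z_{U} = \sum_{\gamma} (1-w(|\gamma|)) \cdot B(\gamma) \cdot
  Z_{U \cup \gamma}(\gamma) ,
\label{eq_step}
\end{equation}
where $\gamma$ ranges over the cycles of length less than $s$ that contain $u$
and avoid $U$. Their total weight is at most $s/d$.

We show by descending induction on $|U|$ that
$Z_{U \cup u} \leq (1+4s/d) Z_{U}$. The induction hypothesis and
Theorem~\ref{thm_local} give
$Z_{U \cup \gamma}(\gamma) = (1+O(\zeta)) Z_{U \cup u}$. Inserting this
in~(\ref{eq_step}) proves the bound, and also that
$$ \log (Z_{U}/Z_{U \cup u}) = - \sum_{\gamma} (1-w(|\gamma|)) \cdot B(\gamma)
   + O(s\zeta/d) . $$
Add the $n$ indices to $U$ one at a time. Each cycle shorter than $s$ occurs
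exactly once. The cycles of length $\ell$ have total weight
$\tr(B^{\ell})/\ell + O(\ell n/d^{2})$, since the closed walks that repeat a
vertex at two given times have weight at most $n/d^{2}$. This proves the
formula. The proportion in the last statement is at most
$B(\gamma) Z_{\gamma}(\gamma)/Z_{\emptyset} \leq 2B(\gamma)$.
\end{proof}

For the long cycles we need to know that random principal submatrices remain
balanced. Results of this kind were applied to Hamiltonicity in~\cite{FHMV}.

\begin{lemma}
Let $P$ be $(D,\varepsilon)$-balanced, where $\varepsilon \leq \xi$. Let $R$ be a
random set that contains each index with probability $p \geq t^{-5}$, where
$pD \geq \sqrt{d}$. Suppose that the indices fall into at most $t^{5}$ classes,
within each of which the events $i \in R$ are independent. Then the principal
submatrix $p^{-1} P[R]$ is $(pD, \varepsilon+\xi)$-balanced with probability at
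least $1 - n^{-t^{4}}$.
\label{lem_sample}
\end{lemma}
\begin{proof}
Let $m$ be the order of $P$, and let $Y_{i}$ be positive semidefinite matrices
of order at most $m$, with $\|Y_{i}\| \leq 3/\sqrt{D}$ and
$\|\sum_{i} Y_{i}\| \leq 2$. For a sum over one class, the matrix Hoeffding
inequality~\cite[Theorem~1.3]{Tropp} states that
$$ \Prob\left( \Big\| \sum_{i} (1_{i \in R} - p) Y_{i} \Big\| \geq x \right)
   \leq 2m \cdot e^{-x^{2}/(8v)} , \qquad \mbox{where }
   v = \Big\| \sum_{i} Y_{i}^{2} \Big\| \leq 6/\sqrt{D} . $$
Take $x = p\xi/t^{5}$ and recall that $\sqrt{D} \geq t^{100}$. It follows that
$p^{-1} \sum_{i \in R} Y_{i}$ is within $\xi$ of $\sum_{i} Y_{i}$, except with
probability at most $e^{-t^{19}}$.

The scalar case shows that the line sums change by at most $\xi$, and that
$|R|/(pm)$ is within $\xi$ of $1$. Next let $F = P - J$. By the singular value
decomposition we can write $F_{ij} = a_{i}^{T} b_{j}$, where both
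$\sum a_{i}a_{i}^{T}$ and $\sum b_{i}b_{i}^{T}$ equal the diagonal matrix of
singular values. Here
$\|a_{i}\|^{2} = ((FF^{T})^{1/2})_{ii} \leq ((FF^{T})_{ii})^{1/2} \leq
3/\sqrt{D}$, and likewise for $b_{i}$. Hence
$$ p^{-1} \|F[R]\| \leq
   \Big\| p^{-1} \sum_{i \in R} a_{i}a_{i}^{T} \Big\|^{1/2} \cdot
   \Big\| p^{-1} \sum_{i \in R} b_{i}b_{i}^{T} \Big\|^{1/2}
   \leq \|F\| + \xi . $$
Since $p^{-1}P[R] - J = p^{-1}F[R] + (|R|/(pm) - 1) J$, a union bound over these
$2m+3$ estimates proves the lemma.
\end{proof}

The next proposition is the central step. We reveal a random permutation one
trajectory at a time, as is done for card shuffles in~\cite{HMR}. This controls
only half of the permutation. A sieve then shows that half of it, together with
the sign, is enough. The sign plays the role that parity plays in Bombieri's
asymptotic sieve~\cite{Bombieri}.

\begin{proposition}
Let $V_{0}, \ldots, V_{L}$ be sets of size $m$ with $V_{L} = V_{0}$. For
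$1 \leq j \leq L$ let $A_{j}$ be a $(2\sqrt{d},\xi)$-balanced matrix with rows
$V_{j-1}$, columns $V_{j}$ and positive permanent. Choose bijections
$\sigma_{j} : V_{j-1} \longrightarrow V_{j}$ independently, with probabilities
proportional to $A_{j}(\sigma_{j})$. Then $\pi = \sigma_{L} \cdots \sigma_{1}$
has exactly one cycle with probability $1/m + O(n^{-4})$.
\label{prop_layers}
\end{proposition}
\begin{proof}
The \emph{strand} starting at $x \in V_{0}$ is the sequence
$x, \sigma_{1}(x), \ldots, \pi(x)$. We reveal $h = \lfloor m/2 \rfloor$ strands,
one entry at a time. Each strand starts where the previous one ended, except
that at the beginning, and whenever a cycle of $\pi$ has just been closed, we
start at a uniformly random unused point. Let $b_{k}$ indicate whether the
$k$th strand closes a cycle.

After $k$ strands, the unrevealed parts of the $\sigma_{j}$ are independent.
They are distributed according to the matrices $A_{j}^{(k)}$, obtained from
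$A_{j}$ by deleting the used lines and multiplying by $m/(m-k)$. Thus the next
strand is a Markov chain. Its $j$th transition matrix $M_{j}^{(k)}$ is the
expectation of a permutation matrix, and so is doubly stochastic. Let $T$ be the
least $k \leq h$ such that some $A_{j}^{(k)}$ is not $(\sqrt{d},2\xi)$-balanced,
with $T = \infty$ if there is none. If $T>k$, then Corollary~\ref{cor_local}
gives
\begin{equation}
  M_{j}^{(k)} = (1+O(t^{-10})) \cdot A_{j}^{(k)} \mbox{ entrywise, \quad and
  so \quad} \|M_{j}^{(k)} - J\| \leq 1 - \delta/2 .
\label{eq_marginal}
\end{equation}
In that case any $L/2 = t^{4}$ consecutive steps take strand $k+1$, from any
position, to a distribution within $\eta = n^{-5t^{3}}$ of uniform on the unused
points. All distances between distributions are in total variation.

\emph{Step 1: with high probability $T = \infty$.}
Fix $j$ and condition on $\sigma_{j}$. This does not affect the other
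bijections. Let $y_{k}$ be the point of strand $k$ in $V_{j-1}$. Up to scaling
and the order of its columns, $A_{j}^{(k)}$ is the principal submatrix of
$(A_{j})_{\sigma_{j}}$ on the complement of $\{y_{1}, \ldots, y_{k}\}$. The
point $y_{1}$ is uniform.

Suppose that $j > L/2$. Given the first $k$ strands with $T>k$, the first $L/2$
steps of the next strand bring $y_{k+1}$ within $\eta$ of uniform on the unused
points. Now suppose that $j \leq L/2$, and condition on everything up to
$y_{k}$, with $T>k-1$. The last $L/2$ steps bring the end of strand $k$ within
$\eta$ of uniform on the unused ends. These are the unused starts together with
the first point of the current cycle. So the next start is within $\eta$ of
uniform on the unused starts. The matrices
$M_{1}^{(k)}, \ldots, M_{j-1}^{(k)}$ are already determined and are doubly
stochastic, so $y_{k+1}$ is again within $\eta$ of uniform.

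In both cases we can couple $(y_{k})$, term by term, with a uniformly random
ordering of $V_{j-1}$, so that the two agree for all $k \leq \min(T,h)$ except
with probability $m\eta$. A uniform set of size $m-k$ is a binomial random set
of density $(m-k)/m$, conditioned on an event of probability at least
$1/(m+1)$. Lemma~\ref{lem_sample} and a union bound over $j$ and $k$ now give
$$ \Prob(T \leq h) \leq L \cdot \left( m\eta + m(m+1) \, n^{-t^{4}} \right)
   \leq n^{-4t^{3}} . $$

\emph{Step 2: comparison with a uniform permutation.}
Exactly one of the $m-k$ unused ends would make strand $k+1$ close a cycle. So
if $T>k$, the conditional probability that $b_{k+1} = 1$ is within $\eta$ of
$1/(m-k)$. Next suppose that $T>h$, and let $A' = A_{1}^{(h)}$ have order
$m' \geq \sqrt{d}/2$. The conditional expectation of $\sgn(\pi)$ is at most
$|\det(A')|/\per(A')$ in absolute value. Hadamard's inequality gives
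$|\det(A')| \leq (2/\sqrt{d})^{m'/2}$. A doubly stochastic matrix of order $m'$
has permanent at least $m'!/m'^{m'}$, by the theorem of Egorychev and
Falikman~\cite{Eg,Fa}. Hence~(\ref{eq_marginal}) gives
$\per(A') \geq (2e)^{-m'}$, and the ratio is at most $e^{-m'} \leq \eta$. We
conclude that the distribution of $(b_{1}, \ldots, b_{h}, \sgn(\pi))$ is within
$n^{-t^{3}}$ of the one obtained from a uniform permutation of $V_{0}$.

Let $\ell_{1}, \ldots, \ell_{r}$ be positive integers with sum less than $m/2$,
and let $X$ be the number of $r$-tuples of distinct cycles of $\pi$ with these
lengths. Given $\pi$, the first $r$ cycles revealed have these lengths with
probability
$$ X \cdot \prod_{i=1}^{r}
   \frac{\ell_{i}}{m - \ell_{1} - \cdots - \ell_{i-1}} . $$
This event is determined by $b_{1}, \ldots, b_{h}$. Hence $X$ times the
indicator of either sign has expectation within $m^{r} n^{-t^{3}}$ of its value
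for a uniform permutation.

\emph{Step 3: the sieve.}
Let $c$ be the number of cycles of $\pi$. Its parity is determined by
$\sgn(\pi)$. For a set $S$ of cycles let $\ell(S)$ be their total length. Put
$R = 3t^{2}$ and
$$ Y = 1_{c \text{ odd}} \cdot \sum_{|S| \leq R, \;\, \ell(S) < m/2}
   (-1)^{|S|} \cdot \left( 1 - \frac{2\ell(S)}{m} \right) . $$
When $c$ is odd, the summand is unchanged by complementing $S$. If also
$c \leq R$, then $Y$ is therefore half of the sum over all sets $S$. That sum is
$2$ for $c=1$ and $0$ for $c \geq 2$. So $Y = 1_{c=1}$ whenever $c \leq R$.

For $c>R$ we have $|Y| \leq \sum_{r \leq R} {c \choose r}$. Let $N_{r}$ count the
sets $S$ with $|S| = r$ and $\ell(S) < m/2$. The $\lfloor c/3 \rfloor$ shortest
cycles show that $N_{r} \geq {\lfloor c/3 \rfloor \choose r}$. If $R < c < 6R$,
then $|Y| \leq 64^{R}$ and $N_{R/3} \geq 1$. If $c \geq 6R$, then
$|Y| \leq (ec/R)^{R}$ and $N_{R} \geq (c/(4R))^{R}$. Thus in all cases
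\begin{equation}
  |Y - 1_{c=1}| \leq 64^{R} \cdot (N_{R/3} + N_{R}) .
\label{eq_sieve}
\end{equation}
For a uniform permutation $\Ex N_{r} \leq (1+\log m)^{r}/r! \leq (et/r)^{r}$,
so the right side of~(\ref{eq_sieve}) has expectation at most
$2 \cdot (64^{3}e/t)^{t^{2}} \leq n^{-5}$. By Step~2, the expectations of $Y$,
$N_{R/3}$ and $N_{R}$ differ from their uniform values by at most
$2(R+1) \, m^{2R} n^{-t^{3}} \leq 64^{-R} n^{-5}$. Hence $\Prob(c=1)$ is within
$O(n^{-5})$ of its uniform value $1/m$.
\end{proof}

\begin{proof_}{Proof of Theorem~\ref{thm_ham}}
Choose $\sigma$ with probability $B(\sigma)/\per(B)$. Independently, mark each
vertex with probability $q = 1/(L+1)$. Call a marked vertex $v$ a
\emph{leader} if none of $\sigma(v), \ldots, \sigma^{L}(v)$ is marked. Let
$V_{0}$ be the set of leaders, let $m = |V_{0}|$, and put
$V_{j} = \sigma^{j}(V_{0})$ for $j \leq L$. These $L+1$ sets are disjoint. A
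vertex on a cycle longer than $L$ is a leader with probability
$p = q(1-q)^{L} \geq q/e$. Let $A_{j}$ be $p^{-1}$ times the submatrix of $B$
with rows $V_{j-1}$ and columns $V_{j}$. Consider the following events.
\begin{itemize}
\item[$\mathcal{H}$:] $\sigma$ has exactly one cycle.
\item[$\mathcal{M}$:] Every cycle of $\sigma$ contains a leader.
\item[$\mathcal{N}$:] Every cycle of $\sigma$ is longer than $L$.
\item[$\mathcal{B}$:] $m \geq 1$ and every $A_{j}$ is
$(2\sqrt{d},\xi)$-balanced.
\end{itemize}
Both $\mathcal{H}$ and $\mathcal{M}$ imply $\mathcal{N}$. Fix $\sigma$ in
$\mathcal{N}$. Whether a vertex lies in $V_{j-1}$ depends on the marks in an arc
of $L+1$ vertices. Each arc meets at most $2L$ others, so the vertices fall into
$2L+1$ classes of independent events. Applying Lemma~\ref{lem_sample} to
$B_{\sigma}$ gives
\begin{equation}
  \Prob(\mathcal{B} \mid \sigma) \geq 1 - n^{-10}
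  \qquad \mbox{for every $\sigma$ in $\mathcal{N}$.}
\label{eq_good}
\end{equation}

Now condition on the marks, on the sets $V_{0}, \ldots, V_{L}$, and on the
values of $\sigma$ outside $V_{0} \cup \cdots \cup V_{L-1}$. These data
determine whether $\mathcal{M}$ and $\mathcal{B}$ hold. Any choice of bijections
$V_{j-1} \longrightarrow V_{j}$ is consistent with the data. Indeed,
$V_{1}, \ldots, V_{L}$ contain no marks, so the leaders remain leaders, and the
path from any other mark to the next mark uses none of these bijections. Hence
the bijections are independent, with probabilities proportional to their
weights in the $A_{j}$. Identify each point of $V_{L}$ with the first leader
that follows it. On $\mathcal{M}$, the event $\mathcal{H}$ says that the
composite of the bijections has one cycle. By Proposition~\ref{prop_layers},
$$ \Ex( m \cdot 1_{\mathcal{H} \cap \mathcal{B}} )
   = (1+O(n^{-3})) \cdot \Prob(\mathcal{M} \cap \mathcal{B}) . $$
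By~(\ref{eq_good}) the left side is
$(1+O(n^{-3})) \cdot pn \cdot \Prob(\mathcal{H})$, and
$\Prob(\mathcal{M} \cap \mathcal{B})$ differs from $\Prob(\mathcal{M})$ by at
most $n^{-10} \, \Prob(\mathcal{N})$.

Let $w(\ell)$ be the probability that a cycle of length $\ell$ contains a
leader, so that $\Prob(\mathcal{M}) = \Ex \prod_{\gamma} w(|\gamma|)$. We have
$w(\ell) = 0$ for $\ell \leq L$. For $\ell > L$ we have
$w(\ell) \geq (L+1)p \geq 1/e$, since $L+1$ consecutive vertices include at most
one leader. For $\ell \geq s$ we have
$1 - w(\ell) \leq (1-p)^{\lfloor s/(L+1) \rfloor} \leq n^{-10}$. So at the cost
of a factor $1+O(n^{-9})$ we may take $w$ to be a cycle weight.

Apply the last statement of Proposition~\ref{prop_short} to the cycle weight
$1_{\ell > L}$. Given $\mathcal{N}$, the expected number of cycles shorter than
$s$ is at most $\sum_{L < \ell < s} 2\tr(B^{\ell})/\ell \leq 4 \log s$. By
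Jensen's inequality, $\Prob(\mathcal{M} \mid \mathcal{N}) \geq s^{-4}/2 \geq 1/n$.
Therefore
$$ pn \cdot \Prob(\mathcal{H}) = (1+O(n^{-3})) \cdot \Prob(\mathcal{M}) . $$
Next apply Proposition~\ref{prop_short} to $w$. We have
$\tr(B^{\ell}) = 1 + \tr(E^{\ell})$, and the traces $\tr(E^{\ell})$ with
$\ell > L$ have absolute values summing to $O(n^{-8})$. Hence
$$ \frac{\ham(B)}{\per(B)} = \Prob(\mathcal{H}) \approx
   \kappa \cdot \det(I-E) , \qquad \mbox{where }
   \kappa = \frac{1}{pn} \cdot
   \exp\left( - \sum_{\ell < s} \frac{1-w(\ell)}{\ell} \right) . $$
The number $\kappa$ depends only on $n$ and $t$. Taking $B=J$ shows that
$\kappa \approx 1/n$. This proves the first formula, and the second follows
from Theorem~\ref{thm_per}.
\end{proof_}

For a $d$-regular digraph, $B = A/d$ yields~(\ref{eq_main}). For graphs the
formula simplifies.

\begin{corollary}
Let $G$ be a $d$-regular graph with adjacency eigenvalues
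$d, \lambda_{2}, \ldots, \lambda_{n}$, where $|\lambda_{i}| \leq (1-\delta)d$
and $d \geq t^{500}$. Then the number of Hamiltonian cycles of $G$ is
$$ \approx \frac{(n-1)!}{2} \cdot \left(\frac{d}{n}\right)^{n} \cdot
   \prod_{i=2}^{n} \sqrt{\frac{d-\lambda_{i}}{d+\lambda_{i}}} . $$
\label{cor_graph}
\end{corollary}

Irregular digraphs can be handled by scaling. For example, above the Dirac
threshold the error factor $e^{o(n)}$ of~\cite{CK} becomes $1+o(1)$.

\begin{corollary}
Fix $\varepsilon > 0$. Let $A$ be the adjacency matrix of a digraph whose
in-degrees and out-degrees are all at least $(1/2+\varepsilon)n$. For large $n$
there are positive numbers $x_{i}$ and $y_{j}$ such that
$B = (x_{i} A_{ij} y_{j})$ is doubly stochastic, and the number of Hamiltonian
cycles is
$$ \left( 1 + O_{\varepsilon}\!\left(\frac{\log^{50} n}{n}\right) \right) \cdot
   \frac{(n-1)!}{n^{n} \cdot \prod_{i} x_{i}y_{i}} \cdot
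   \frac{\det(I-E)}{\sqrt{\det(I-EE^{T})}} . $$
\end{corollary}
\begin{proof}
By Hall's theorem every nonzero entry of $A$ lies in a rook placement, so the
scaling exists by~\cite{SK}. Fix $i$ and $j$. The entries of $B$ whose row is an
in-neighbor of $j$ and whose column is an out-neighbor of $i$ have sum at least
$2\varepsilon n$. The sum of $x_{a}y_{b}$ over all these cells is
$1/(x_{i}y_{j})$. Hence $x_{i}y_{j} \leq 1/(2\varepsilon n)$ for all $i$ and
$j$, and inserting this bound in the same sum gives
$x_{i}y_{j} \geq 2\varepsilon/n$. It follows that the entries of $BB^{T}$ are at
least $8\varepsilon^{3}/n$. Thus $B$ is a
$(2\varepsilon n, 4\varepsilon^{3})$-expander, and
$\ham(B) = \ham(A) \prod_{i} x_{i}y_{i}$.
\end{proof}

\section{The number of Hamiltonian paths}

We return to bipartite graphs and to the identity~(\ref{eq_Joyal}). Paths and
cycles in a bipartite graph are counted without a direction.

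\begin{theorem}
Let $G$ be a $d$-regular bipartite graph with $n$ vertices in each part and
biadjacency matrix $A$, and suppose that $B = A/d$ is a $(d,\delta)$-expander.
Then
$$ h(G) \approx r(G)^{2} \cdot \frac{n^{2} \cdot \tau(G)}{\prod_{v} \deg(v)}
   \approx n!^{2} \cdot \left(\frac{d}{n}\right)^{2n-1} , $$
and the number of Hamiltonian cycles of $G$ is
$\approx \frac{1}{2} \cdot n! \cdot (n-1)! \cdot (d/n)^{2n}$.
\label{thm_bip}
\end{theorem}

Let $\hp(B)$ be the sum of $B_{a_{1}a_{2}} \cdots B_{a_{n-1}a_{n}}$ over all
orderings $a_{1}, \ldots, a_{n}$ of the indices.

\begin{proposition}
Every $(d,\delta)$-expander $B$ satisfies $\hp(B) \approx n^{2} \cdot \ham(B)$.
\label{prop_path}
\end{proposition}
\begin{proof}
Border $(1-1/n)B$ by a row and a column of entries $1/n$, with a zero in the
corner. The resulting matrix $B'$ is doubly stochastic, its entries are at most
$1/d$, and
$$ \ham(B') = (1-1/n)^{n-1} \cdot n^{-2} \cdot \hp(B) . $$
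The matrix $B' - J$ is orthogonally similar to the direct sum of $(1-1/n)E$ and
the scalar $-1/n$. So Theorem~\ref{thm_ham} applies to $B'$ with gap $\delta/2$,
since this at most triples $t$ and $d \geq (3t)^{400}$. For $k \geq 1$ the
traces of $E^{k}$ and $(EE^{T})^{k}$ are at most $n/d$ in absolute value, and
those with $k>t$ are negligible. Expanding the logarithms shows that the two
determinants for $B'$ differ from those for $B$ by factors $1+O(t/d)$. Finally,
$(1-1/n)^{1-n} \cdot n!/(n+1)^{n+1} \approx (n-1)!/n^{n}$.
\end{proof}

\begin{proof_}{Proof of Theorem~\ref{thm_bip}}
A Hamiltonian path of $G$ contains exactly one perfect matching $\sigma$, and
contracting it leaves a directed Hamiltonian path of $A_{\sigma}$. A Hamiltonian
cycle contains two perfect matchings. Thus
$h(G) = d^{2n-1} \sum_{\sigma} B(\sigma) \hp(B_{\sigma})$, and there are
$\frac{1}{2} d^{2n} \sum_{\sigma} B(\sigma) \ham(B_{\sigma})$ Hamiltonian
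cycles. Each $B_{\sigma}$ is a $(d,\delta)$-expander with the same permanent as
$B$. By Theorem~\ref{thm_ham},
$$ \sum_{\sigma} B(\sigma) \ham(B_{\sigma}) \approx \frac{\per(B)}{n} \cdot
   g(1) , \qquad \mbox{where }
   g(u) = \sum_{\sigma} B(\sigma) \cdot \det(I - E\Sigma^{T})^{u} . $$
For $0 \leq u \leq 1$ the function $f(\sigma) = \det(I - E\Sigma^{T})^{u}$ is
smooth by~(\ref{eq_update}). Choosing $\sigma$ with probability proportional to
$f(\sigma)B(\sigma)$ and using Lemma~\ref{lem_trace}, we find that
$$ \frac{g'(u)}{g(u)} = - \sum_{k \geq 1} \frac{\Ex \tr(B_{\sigma}^{k}) - 1}{k}
   = \log \det(I - EE^{T}) + O(t \zeta n/d) . $$
Hence $g(1) \approx \per(B) \det(I-EE^{T})$, and Theorem~\ref{thm_per} gives
$$ n \cdot \sum_{\sigma} B(\sigma) \ham(B_{\sigma}) \approx
   \per(B)^{2} \cdot \det(I-EE^{T}) \approx (n!/n^{n})^{2} . $$
Together with Proposition~\ref{prop_path} this yields both counts. It also
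yields $h(G) \approx r(G)^{2} \cdot (n/d) \cdot \det(I-EE^{T})$. The Laplacian
eigenvalues of $G$ are $d(1 \pm \mu)$, where $\mu$ ranges over the singular
values of $B$. So the matrix-tree theorem gives
$\tau(G) = d^{2n-1} \det(I-EE^{T})/n$, which completes the proof.
\end{proof_}

The counts in Theorem~\ref{thm_bip} are the expected counts in a random
bipartite graph of the same density. Thus a regular bipartite expander with
many perfect matchings has correspondingly few spanning trees, and the two
effects on its Hamiltonian paths cancel. Combining the theorem with the Ferrers
bound $n^{2}\tau(G) \leq \prod_{v} \deg(v)$ of~\cite{Ho} gives an analogue of
that bound for paths.

\begin{corollary}
The graphs in Theorem~\ref{thm_bip} satisfy
$h(G) \leq r(G)^{2} \cdot \exp(O(t^{50} n/d^{2}))$.
\end{corollary}

\section{Concluding remarks}

Our formulas are asymptotically exact only when $d$ is somewhat larger than
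$\sqrt{n}$, and this seems to be their true range. For fixed $d \geq 3$, the
number of Hamiltonian cycles in a random $d$-regular graph~\cite{RW,Janson}
grows at the exponential rate
$$ (d-1) \cdot \left(\frac{d-2}{d}\right)^{(d-2)/2}
   = \frac{d}{e} \cdot \exp\left( \frac{1}{6d^{2}} + O(d^{-3}) \right) , $$
whereas the expression in Corollary~\ref{cor_graph} grows at the rate $d/e$. Is
there a full expansion of the logarithm in powers of $1/d$, whose terms count
homomorphisms of small graphs? Which is the first term that distinguishes two
regular bipartite expanders?

The restriction to polylogarithmic degree first enters in
Theorem~\ref{thm_local}, where a walk must mix before it meets itself. Does
Theorem~\ref{thm_ham} hold with error $\exp(O_{\delta}(n/d^{2}))$ for all $d$
above a constant depending on $\delta$?

Lastly, the proof of~(\ref{eq_Joyal}) for Ferrers graphs compares trees with
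functions, whereas ours evaluates the two sides separately. It would be
interesting to find an approximate version of Joyal's bijection that explains
both cases.

\end{document}
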